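\documentclass[11pt]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{fullpage}

\newtheorem{claim}{Claim}
\newtheorem{theorem}{Theorem}

\newcommand{\Exp}{\mathbb{E}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\pr}[1]{|#1\rangle\langle #1|}
\newcommand{\ev}[2]{\langle #1|#2|#1\rangle}
\newcommand{\Esq}{E_{\mathrm{sq}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\polylog}{polylog}

\title{The Sharp Approximation Ratio for Max $k$-Local Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a classical polynomial-time algorithm that approximates the largest eigenvalue of any sum of positive semidefinite $k$-local terms on qubits within a factor of $(1-o_k(1))k/2^k$. The leading constant matches the hardness results for Boolean Max $k$-CSP, so quantum constraints are asymptotically no harder to approximate than classical ones. For qudits of any fixed dimension $q$, the guarantee is $(1-o_k(1))(q-1)k/q^k$. The proof combines the common-component analysis of Gaussian rounding from~\cite{Mak} with a structure theorem that replaces the optimal state by a product of pure states on blocks of $O(\log k)$ qudits.
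\end{abstract}

\section{Introduction}

Gharibian and Kempe~\cite{GK} introduced Max $k$-Local Hamiltonian as the quantum counterpart of Max $k$-CSP. On qudits of dimension $q$, a random assignment gives a $q^{-k}$ approximation. They proved that some product state achieves ratio $q^{1-k}$, nearly attained this ratio algorithmically on dense instances, and asked what can be done in polynomial time on general ones. For $k=q=2$, Hallgren, Lee, and Parekh~\cite{HLP} beat the random assignment, and Parekh and Thompson~\cite{PT1,PT2} reached ratio $1/2$. Better guarantees for larger $k$ are known for dense~\cite{BH} and bounded-degree~\cite{AGMS} instances. For general instances with $k\ge3$, we know of no published ratio above $q^{-k}$.

The classical problem is much better understood. Ratios $\Omega(k/2^k)$ and $\Omega(qk/q^k)$ were obtained in~\cite{CMM,MM}. Recently, Makarychev~\cite{Mak} and Bakshi~\cite{Bakshi} independently raised the Boolean leading constant to $1$, using the Gaussian inequalities of Mulgund~\cite{Mulgund}. We show that the same constant can be achieved for the quantum problem. More generally, Theorem~\ref{thm:main} gives ratio $(1-o_k(1))(q-1)k/q^k$ for every fixed $q$.

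Hardness results for Max $k$-CSP apply here, since it is the special case of diagonal terms. For qubits, De and Mossel~\cite{DM}, sharpening~\cite{AM}, ruled out ratio $(k+2)/2^k+\varepsilon$ under the Unique Games Conjecture. Under that conjecture, the approximation threshold of Max $k$-Local Hamiltonian on qubits is therefore $(1+o_k(1))k/2^k$. When $q$ is a prime power and $k=(q^r-1)/(q-1)$, Chan's theorem~\cite{Chan}, applied to the simplex code, shows that ratio $((q-1)k+1)/q^k+\varepsilon$ is NP-hard. So for every prime power $q$, our leading constant cannot be improved unless $P=NP$.

\medskip\noindent\textbf{Overview.}
The analysis in~\cite{Mak} isolates a component shared by the SDP vectors of a clause and conditions on the corresponding Gaussian coordinate. Once the SDP value of the clause is slightly above $1/k$, the gain from this coordinate outweighs the loss from all remaining correlations. A random assignment takes care of the other clauses. We follow this plan. For a quantum clause $C$ whose SDP value $s$ is of order $1/k$, we obtain
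\[
q^k\,\Exp[\text{energy of }C]\ \ge\ \exp\left(\frac{\sqrt k}{2}\Bigl(ks-\frac1{q-1}-o_k(1)\Bigr)\right).
\]
The energy is not an orthant probability, so we control the remaining correlations by Jensen's inequality for operators in place of Mulgund's theorem.

The main new difficulty is to find a relaxation whose solutions have a common component, and whose value is at least $(1-o_k(1))OPT$. Our SDP describes products of pure states on small blocks. In Section~\ref{sec:structure} we prove that it has such a value unless a simple clustering step already finds a good enough state.

\medskip\noindent\textbf{Related work:}
We borrow several other ideas. Removing correlations by measuring a few qudits is due to Brand\~ao and Harrow~\cite{BH}. We use region growing as in~\cite{LR} and local distributions as in~\cite{Rag}. Fixing most variables at random and adapting the rest to them appears in~\cite{BMO}. The operator $\Pi$ in Claim~\ref{claim:obs} is a variant of the state certification test of Huang, Preskill, and Soleimanifar~\cite{HPS}.

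\section{The algorithm}

An instance is a sum $H$ of positive semidefinite operators, each acting on at most $k$ qudits from a set $V$. The goal is to find a state $\rho$ whose energy $\tr H\rho$ is close to $OPT=\lambda_{\max}(H)$. After padding the terms with identities, diagonalizing them, and rescaling, we have
\[
H=\sum_C w_C\pr{\psi_C},\qquad w_C>0,\qquad \sum_Cw_C=1.
\]
Here a \emph{clause} $C$ consists of a set of exactly $k$ qudits, also denoted by $C$, and a unit vector $\psi_C$ on it. We assume that every qudit lies in some clause. Let $w(u)$ be the total weight of clauses containing $u$, and $w(u,v)$ the weight of those containing both $u$ and $v$. A subscript set denotes a reduced state, as in $\rho_S$ or $(\psi_C)_S$. For an operator $A$ on $K$ and $S\subseteq K$, we write $A^S=q^{-|K\setminus S|}\tr_{K\setminus S}A$.

As in~\cite{GK}, $q$ and $k$ are constants for the purposes of running time. Asymptotic notation refers to $k\to\infty$ with $q$ fixed, and $k$ is always assumed to be large enough. We describe the algorithm in exact arithmetic. Put
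\[
J=k^{1/500},\qquad \delta=J^{-1/4},\qquad \ell=\lceil7\log_2k\rceil,\qquad \varepsilon=k^{-1/4}.
\]

\paragraph{Clustering step}
For every nonempty $X\subseteq V$ with $|X|\le2^k$, define the operator
\[
H_X=\sum_{C:\,C\cap X\ne\emptyset}w_C\,q^{|C\cap X|}(\psi_C)_{C\cap X}
\]
on $X$. Scan these sets in decreasing order of $\lambda_{\max}(H_X)/|X|$, and select each set that is disjoint from those already selected. The selected sets partition $V$. For $u$ in a selected set $X$, let $\pi(u)=\lambda_{\max}(H_X)/|X|$. Every set meets a selected set that is scanned no later, and $\lambda_{\max}(H_{\{u\}})\ge w(u)$. Hence
\begin{equation}\label{eq:price}
\lambda_{\max}(H_X)\le|X|\max_{u\in X}\pi(u)\quad\text{for }|X|\le2^k,\qquad\text{and}\qquad \pi(u)\ge w(u).
\end{equation}

Suppose that $\sum_u\pi(u)\ge k^3$. Activate each selected set independently with probability $1/k$. Put a top eigenvector of $H_X$ on each active $X$, and the maximally mixed state elsewhere. A selected set meeting $C$ is the only active set meeting $C$ with probability at least $1/(ek)$. So the expected energy is at least
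\begin{equation}\label{eq:cluster}
\frac{1}{ek\,q^{k}}\sum_u\pi(u)\ge\frac{k^2}{e\,q^k},
\end{equation}
and the algorithm outputs this state. Until Section~\ref{sec:final}, we assume that $\sum_u\pi(u)<k^3$.

\paragraph{SDP relaxation}
Let $\Gamma(\alpha)$ be the graph on $V$ that joins $u$ and $v$ if $w(u,v)\ge\alpha\max(\pi(u),\pi(v))$. By~\eqref{eq:price}, its degree is at most $k/\alpha$. Let $G$ join the pairs at distance at most $2$ in $\Gamma(2^{-J})$.

A \emph{label} $j=(K_j,\chi_j)$ is a nonempty clique $K_j$ of $G$ of size at most $\ell$, together with a unit vector $\chi_j$ on $K_j$. The vector is taken from a fixed finite net in which every unit vector has a neighbor of squared overlap at least $1-1/J$. A \emph{packing} is a set of labels whose supports $K_j$ are disjoint.

A clause $C$ is \emph{split} if it has a family of subsets, called \emph{cells}, such that:
\begin{itemize}
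\item different cells are at distance more than $4$ in $G$;
\item for each cell $c$, the set $U_c=\{u\in C:\operatorname{dist}_G(u,c)\le2\}$ has size at most $4J^4$;
\item the set $\partial$ of qudits of $C$ outside the cells has size at most $\delta^3k/(2\ell)$.
\end{itemize}
Fix one such family for every split clause. For a packing $\calX$, define
\[
N_{C,\calX}=kI-\sum_{j\in\calX:\ K_j\text{ lies in a cell of }C}|K_j|\,\pr{\chi_j}.
\]
The projectors in this sum are commuting tests, and $N_{C,\calX}$ counts the qudits not covered by a passed test. Let $P_{C,\calX}$ project onto the eigenspaces of $N_{C,\calX}$ with eigenvalue at most $\delta^3k$.

The SDP has a real vector $v_j$ for each label. For each clause $C$ it has a probability distribution $\mu_C$ on packings of labels that meet $C$.
\begin{align*}
\text{maximize: }&\sum_{C\text{ split}}w_Cs_C,\quad\text{where }s_C=\Exp_{\calX\sim\mu_C}\ev{\psi_C}{P_{C,\calX}}\\
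\text{subject to }&\langle v_j,v_{j'}\rangle=\Pr_{\calX\sim\mu_C}(j,j'\in\calX)\quad\text{for all $C$ and all labels $j,j'$ meeting $C$.}
\end{align*}
It has polynomial size, and every packing gives a feasible solution.

\paragraph{Observables}
Fix finitely many orthonormal bases of $\mathbb C^q$ whose rank-one projectors span the Hermitian matrices, and let $\Omega$ be their disjoint union. We identify $x\in\Omega^K$ with a product vector. For $h:\Omega^K\to\mathbb R$, let
\[
\Op(h)=q^{|K|}\,\Exp_x\bigl[h(x)\pr{x}\bigr],
\]
where $x$ is uniform. This map is positive and $\Op(1)=I$, so $\|\Op(h)\|\le\|h\|_\infty$. We call $h$ a \emph{symbol} of $\Op(h)$. Taking tensor powers of a right inverse for one qudit shows that every Hermitian $A$ on $r$ qudits has a symbol bounded by $2^{O(r)}\|A\|$.

\begin{claim}\label{claim:obs}
For every label $j=(K,\chi)$ one can compute traceless Hermitian operators $A_j$ and $W_j$ on $K$, with symbols bounded by $\polylog k$, such that $\|A_j\|\le|K|$, $A_j\chi=|K|\chi$, and
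\begin{equation}\label{eq:cost}
(A_j^S)^2-W_j^S\preceq\frac{|S|}{q-1}\,I\qquad\text{for every nonempty }S\subseteq K.
\end{equation}
\end{claim}

\begin{proof}
Let $b=|K|$, let $r_0$ be the least integer with $q^{r_0}-1\ge(q-1)\ell^2$, and put $r=\min(b,r_0)$ and $d=q^r$. Fix $T\subseteq K$ of size $r$. For $x\in\Omega^{K\setminus T}$, let $y_x$ be the normalization of the vector $\langle x|\chi\rangle$ on $T$, or any unit vector if that vector is zero. Define
\[
\Pi=q^{b-r}\,\Exp_x\bigl[\pr x\otimes\pr{y_x}\bigr],\qquad A=\frac{b\,(d\Pi-I)}{d-1},\qquad\kappa=\frac{b(d-2)}{d-1}.
\]
Then $0\preceq\Pi\preceq I$, $\ev\chi\Pi=1$, and $\Pi$ has normalized trace $1/d$. So $A$ is traceless and $A\chi=b\chi$. Since $r=O(\log\ell)$, it has a symbol bounded by $\polylog k$. We take $A_j=A$. The spectrum of every $A^S$ lies in $[-b/(d-1),b]$, and therefore
\[
(A^S)^2-\kappa A^S\preceq\frac{b^2}{d-1}\,I.
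\]
We have $b^2/(d-1)\le1/(q-1)$ except when $q=2$ and $b\in\{2,3,4\}$. Outside these cases, take $W_j=\kappa A$.

In the three remaining cases, $\Pi=\pr\chi$, and $\theta=b^2/(d-1)-1$ lies in $(0,1/3]$. Let $M_u=2\chi_{\{u\}}-I$, which is traceless and has norm at most $1$. Take $W_j=\kappa A-\theta\sum_{u\in K}M_u$. For $|S|\ge2$, the left side of~\eqref{eq:cost} is at most $1+\theta+\theta|S|\le|S|$. For $S=\{u\}$, it equals $\gamma M_u^2-(1-\gamma)M_u$ with $\gamma=b^2/(d-1)^2\le1$, which is at most $I$.
\end{proof}

\paragraph{Rounding procedure}
Make each qudit a \emph{target} independently with probability $1/\ell$, and let $F$ be the set of targets. The symbol of $A_j$ has mean zero. Write it as a sum of martingale differences, one for each $u\in K_j$, so that the term for $u$ has mean zero in $x_u$. Multiply this term by
\[
\mathbf 1[K_j\cap F=\{u\}]\,/\Pr(K_j\cap F=\{u\})
\]
and call the result $h_{j,u}(x,F)$. Define $h'_{j,u}$ from $W_j$ in the same way. All these functions are bounded by $\polylog k$.

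Choose a standard Gaussian vector $g$, and choose $x_v\in\Omega$ uniformly and independently for $v\notin F$. Set
\[
\xi_u=\sum_{j:\,u\in K_j}\Bigl(\varepsilon\langle v_j,g\rangle\,h_{j,u}+\frac{\varepsilon^2}2\|v_j\|^2\,h'_{j,u}\Bigr).
\]
This is zero for $u\notin F$. For a target $u$, it is now a mean-zero function of $x_u$ alone. If $\max_{x_u}|\xi_u|>k^{-1/5}$, replace $\xi_u$ by zero. For each target $u$, independently draw $x_u$ with density $1+\xi_u$ relative to the uniform distribution. Output the product state $x$.

If it did not stop at the clustering step, the algorithm runs this procedure with probability $1/k$. Otherwise it outputs a uniformly random $x\in\Omega^V$, which gives each clause expected energy $q^{-k}$.

\section{Analysis of one clause}

Fix a split clause $C$ with
\begin{equation}\label{eq:heavy}
s_C\ge\frac{1+4\delta}{(q-1)k},\qquad\text{and put}\qquad s_0=\frac{1+3\delta}{(q-1)k}.
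\end{equation}
We drop the subscript $C$, and $\calX$ is distributed according to $\mu_C$. The state $\psi$ may be a superposition of many block-product states, so the SDP has no explicit clause vector. We first extract one.

\begin{claim}\label{claim:common}
There are an event $\calE$ with $\Pr(\calX\in\calE)\ge s_0$ and, on each cell $c$, an operator $R_c$ with $\exp(-k^{-0.9}|c|)I\preceq R_c\preceq I$, such that the following holds. The unit vector $\psi'\propto(\bigotimes_cR_c)\psi$ satisfies $\ev{\psi'}{N_\calX}=o(\delta k)$, uniformly over $\calX\in\calE$.
\end{claim}

\begin{proof}
Call a packing $\calX$ \emph{relevant} if $\ev\psi{P_\calX}\ge k^{-2}$. The operator $\Exp[P_\calX\mathbf 1(\calX\text{ is relevant})]$ has an eigenvector $\zeta$ with eigenvalue at least $s_C-k^{-2}$. Choose a relevant $\calX^*$ that maximizes $\|P_{\calX^*}\zeta\|$, and write $P^*$ and $N^*$ for its operators. Applying $P^*$ to the eigenvalue equation gives $\Exp\|P^*P_\calX\|\ge s_C-k^{-2}$. Hence the event
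\[
\calE=\{\calX:\|P^*P_\calX\|\ge k^{-2}\}
\]
has probability at least $s_C-2k^{-2}\ge s_0$.

Up to an additive constant, $N^*$ is a sum of operators $N_c$ on the cells, with $0\preceq N_c\preceq|c|I$. Let $R_c=\exp(-k^{-0.9}N_c)$. Since $\calX^*$ is relevant, $\psi'$ has weight at most $k^2\exp(-2\delta^3k^{0.1})$ on $\{N^*>2\delta^3k\}$. Thus $\ev{\psi'}{N^*}\le3\delta^3k$.

Fix $\calX\in\calE$. Take a unit vector $\eta_0$ in the range of $P^*$ with $\|P_\calX\eta_0\|\ge k^{-2}$, and let $\eta$ be the normalization of $(I-N_\calX/k)^{\lfloor\sqrt k\rfloor}\eta_0$. Its weight on $\{N_\calX>2\delta^3k\}$ is at most $k^4\exp(-\delta^3\sqrt k)$, so $\ev\eta{N_\calX}\le3\delta^3k$. An operator on $\ell$ qudits changes the eigenvalue of $N^*$ by at most $\ell^2$. Hence $\ev\eta{N^*}\le\delta^3k+\ell^2\sqrt k\le3\delta^3k$.

It remains to compare $\eta$ with $\psi'$. In either state, for $j\in\calX$ inside a cell, let $f_j$ be the probability that some qudit of $K_j$ is not covered by a passed test of $N^*$. Then $\sum_j|K_j|f_j\le3\ell\delta^3k$. When all of $K_j$ is covered by passed tests, its state is determined by $\calX^*$. By the gentle measurement lemma, the marginal on $K_j$ is therefore within trace distance $O(\sqrt{f_j})$ of a state that depends only on $\calX^*$. By Cauchy--Schwarz, the expectations of $N_\calX$ in $\eta$ and $\psi'$ differ by $O(k\sqrt{\ell\delta^3})=o(\delta k)$.
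\end{proof}

For labels meeting $C$, the map $v_j\mapsto\mathbf 1[j\in\calX]$ extends to an isometry into $L^2(\mu_C)$. Projecting the indicator of $\calE$ onto its image gives a vector $z$ with
\begin{equation}\label{eq:z}
\|z\|^2\le\Pr(\calE),\qquad\langle v_j,z\rangle=\Pr(j\in\calX,\ \calE).
\end{equation}
This vector plays the role of the common component $z_C$ in~\cite{Mak}.

\begin{claim}\label{claim:success}
If a split clause satisfies~\eqref{eq:heavy}, then the rounding procedure gives it expected energy at least $k^3/q^k$.
\end{claim}

\begin{proof}
Let $Z(g)$ be $q^k$ times the expected energy of the clause given $g$. The densities of targets outside $C$ integrate to one, so
\[
Z(g)=\Exp_{x,F}\Bigl[q^k|\langle x_C|\psi\rangle|^2\prod_{u\in C}(1+\xi_u)\Bigr],
\]
where $x$ is now uniform on $\Omega^V$. We shift $g$ along the common component by $a=\varepsilon ks_0z/\Pr(\calE)$. By~\eqref{eq:z}, $\|a\|^2\le\varepsilon^2k^2s_0$ and $\langle v_j,a\rangle=\varepsilon ks_0\Pr(j\in\calX\mid\calE)$. A change of measure and Jensen's inequality give
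\begin{equation}\label{eq:shift}
\ln\Exp Z(g)\ge-\tfrac12\varepsilon^2k^2s_0+\Exp\ln Z(g+a).
\end{equation}

\emph{Factorization over cells.}
Let $\hat c$ consist of the cell $c$ and its $G$-neighbors outside $C$. These sets are disjoint, and so are the sets $U_c$. The function $\xi_u$ depends only on the variables at $u$ and its neighbors. So, for $u\in C$, it involves $\hat c$ only if $u\in U_c$. For each $u\in C$ that lies in no $U_c$, we add a formal empty cell with $U_c=\{u\}$ and $R_c=1$.

Let $y$ record $x_v$ and $\mathbf 1[v\in F]$ for all $v\notin\bigcup_c\hat c$. Given $y$, define
\[
\Op_c(f)=q^{|c|}\,\Exp\bigl[f\cdot\pr{x_c}\bigr],\qquad S_c=\Op_c\Bigl(\prod_{u\in U_c}(1+\xi_u)\Bigr),
\]
where the expectation is over $x$ and $F$ on $\hat c$. Each $S_c$ is within $O(J^4k^{-1/5})$ of the identity. For an operator $B(y)$ on the cells, write
\[
\langle B\rangle=\Exp_y\ev{\psi'}{\bigl(q^{|\partial|}\pr{x_\partial}\otimes B(y)\bigr)}.
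\]
This is a normalized positive functional that does not depend on $g$. It equals $\ev{\psi'}B$ when $B$ does not depend on $y$. We have
\[
Z=\Bigl\|\Bigl(\bigotimes_cR_c\Bigr)\psi\Bigr\|^2\Bigl\langle\bigotimes_cR_c^{-1}S_cR_c^{-1}\Bigr\rangle.
\]
Jensen's inequality gives $\ln\langle B\rangle\ge\langle\ln B\rangle$. The logarithm is Lipschitz in operator norm near $I$, so removing the factors $R_c^{-1}$ costs $O(k^{-0.9}|c|)$ per cell. Therefore
\begin{equation}\label{eq:logs}
\ln Z\ge\sum_c\langle\ln S_c\rangle-O(k^{0.1}).
\end{equation}

\emph{Expansion in one cell.}
With sums over $U_c$,
\[
\ln S_c=\Op_c\Bigl(\sum_u\xi_u\Bigr)+\Op_c\Bigl(\sum_{u<v}\xi_u\xi_v\Bigr)-\frac12\Op_c\Bigl(\sum_u\xi_u\Bigr)^2+O(J^{12}k^{-3/5}).
\]
The remainders add up to $O(k^{0.43})$. At the point $g+a$, before truncation, $\xi_u=\varepsilon\alpha_u+\varepsilon^2\beta_u$, where
\[
\alpha_u=\sum_j\langle v_j,g\rangle h_{j,u},\qquad
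\beta_u=\sum_j\Bigl(ks_0\Pr(j\in\calX\mid\calE)\,h_{j,u}+\tfrac12\Pr(j\in\calX)\,h'_{j,u}\Bigr).
\]
A packing has at most one label containing $u$. So for fixed $x$ and $F$, both $|\beta_u|$ and the variance of the Gaussian $\alpha_u$ are at most $\polylog k$. Truncation thus has probability at most $\exp(-k^{0.09})$. Since $q^{2|c|}=\exp(O(k^{0.008}))$, ignoring it changes the sum of the expectations by $o(1)$. The quadratic terms that involve $\beta$ contribute a total of $k\varepsilon^4J^8\polylog k\le k^{0.1}$ in expectation.

For the quadratic terms in $\alpha$, we use $\Exp\langle v_j,g\rangle\langle v_{j'},g\rangle=\Pr(j,j'\in\calX)$. Two different labels of a packing depend on disjoint variables, and $\Op_c$ is multiplicative on such functions. So their cross terms cancel. Also $h_{j,u}h_{j,v}=0$ for $u\ne v$, because each factor requires its own qudit to be the only target in $K_j$. What remains in expectation is
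\[
-\frac{\varepsilon^2}2\,\Exp_\calX\sum_{j\in\calX}\Op_c\Bigl(\sum_{u\in K_j\cap U_c}h_{j,u}\Bigr)^2.
\]

\emph{Summing over cells.}
At most $|\partial|$ labels of a packing meet $\partial$. They contribute at most $\varepsilon^2|\partial|\polylog k=o(\delta\varepsilon^2k)$ in absolute value. For any other label meeting $C$, the set $S=K_j\cap C$ lies in a single cell $c$, and $K_j\subseteq\hat c$. The functions $h_{j,u}$ with $u\notin C$ are annihilated by $\Op_c$. Hence $\Op_c(\sum_{u\in S}h_{j,u})=A_j^S$, and likewise for $W_j$. Write $\sum'$ for the sum over these labels in $\calX$. Since $k^{0.43}=o(\delta\varepsilon^2k)$, inequality~\eqref{eq:logs} yields
\[
\Exp\ln Z(g+a)\ge\varepsilon^2ks_0\,\Exp\Bigl[{\sum}'\langle A_j^S\rangle\Bigm|\calE\Bigr]-\frac{\varepsilon^2}2\,\Exp{\sum}'\bigl\langle(A_j^S)^2-W_j^S\bigr\rangle-o(\delta\varepsilon^2k).
\]

The second sum is at most $k/(q-1)$ by~\eqref{eq:cost}. In the first sum, $A_j\succeq|K_j|(2\pr{\chi_j}-I)$, so the labels inside cells contribute at least $k-2\langle N_\calX\rangle=k-o(\delta k)$ by Claim~\ref{claim:common}. Since $P_\calX\ne0$ on $\calE$, there are at most $\delta^3k$ other labels, and each contributes at least $-\ell$. Combining this with~\eqref{eq:shift},
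\[
\ln\Exp Z(g)\ge\frac{\varepsilon^2k}2\Bigl(ks_0-\frac1{q-1}-o(\delta)\Bigr)=\Omega(\delta\sqrt k)\ge3\ln k.\qedhere
\]
\end{proof}

\section{Analysis of the relaxation}\label{sec:structure}

We now compare the SDP with the quantum optimum.

\begin{theorem}\label{thm:structure}
If $\sum_u\pi(u)<k^3$ and $OPT\ge1/(qk)$, then there is a packing $\calX$ with
\[
\sum_{C\text{ split}}w_C\ev{\psi_C}{P_{C,\calX}}\ge(1-O(1/J))\,OPT.
\]
\end{theorem}

The proof first cuts most clauses into small windows of low entropy. It then cuts the windows into nearly pure pieces, and finally refines the pieces of all clauses into one packing.

We call a quantity \emph{negligible} if it is $2^{-\Omega(J)}$. We write $\Ent(X)$ for the von Neumann entropy of $\rho_X$ in bits, and put
\[
t=\lceil J^{60}\rceil,\qquad m=\lceil J^{74}\rceil,\qquad D=2^{m^4}.
\]
Order $V$ so that $v\le u$ implies $\pi(v)\le\pi(u)$.

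\subsection{Entanglement and correlation}

The squashed entanglement $\Esq(A:S)$ of a state~\cite{CW} is nonnegative and does not increase when a part of $A$ or $S$ is discarded. For disjoint $S_1,S_2,\dots$ it satisfies the monogamy inequality $\sum_i\Esq(A:S_i)\le|A|\log_2q$; see~\cite{KW}. The only other property that we need is the following.

\begin{theorem}[Li and Winter~\cite{LW}]\label{thm:LW}
If $\Esq(A:S)\le\epsilon$ in a state $\rho$ on $AS$, then for every $n$ there is a state on $AS_1\cdots S_n$ whose marginals on $AS_i$ all equal the same state $\sigma$, and $\|\rho-\sigma\|_1\le(n-1)\sqrt{2\epsilon\ln2}$.
\end{theorem}

For $\lambda>0$ and $\tau\succeq0$, let $\Phi_\lambda(\tau)=\tr\tau^2(\tau+\lambda)^{-1}$. This function is $1$-Lipschitz in trace norm. The next claim is an approximate, dimension-free form of the majorization criterion of~\cite{NK,Hir}.

\begin{claim}\label{claim:major}
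If $\Esq(A:S)$ is negligible, then for every projector $Q$ on $S$ and every $\lambda>0$, the value $\Phi_\lambda(Q\rho_{AS}Q)$ exceeds $\Phi_\lambda(Q\rho_SQ)$ by at most a negligible amount.
\end{claim}

\begin{proof}
By Theorem~\ref{thm:LW}, we may replace $\rho_{AS}$ by a state $\sigma$ that extends to $n=2^{\Omega(J)}$ copies of $S$. Let $\tau=I_A\otimes\sigma_S$. We first show that
\begin{equation}\label{eq:reduction}
\tr M(\sigma-\tau)\le O(n^{-1/4})\qquad\text{whenever }0\preceq M\preceq I.
\end{equation}
Let $M'=\tr_AM$, and let $M_i$ and $M_i'$ be the copies of $M$ and $M'$ on $AS_i$ and $S_i$. Write $M=\sum_\alpha\pr{f_\alpha}$ and $f_\alpha=\sum_a|a\rangle\otimes f_{\alpha a}$. For a vector $\Theta$ on $AS_1S_2$, let $\eta_\alpha$ and $\zeta_\alpha$ be its contractions with $f_\alpha$ over $AS_1$ and $AS_2$, respectively. Then
\[
|\ev\Theta{M_1M_2}|=\Bigl|\sum_{\alpha,\beta,a}\langle f_{\alpha a}|\zeta_\beta\rangle\langle\eta_\alpha|f_{\beta a}\rangle\Bigr|\le\tfrac12\ev\Theta{(M_2M_1'+M_1M_2')}.
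\]
Thus $M_iM_j+M_jM_i\preceq M_iM'_j+M_jM'_i$ for $i\ne j$. For the averages $\bar M$ and $\bar M'$ over the $n$ copies, and any unit vector $\Theta$, it follows that
\[
\operatorname{Re}\ev\Theta{\bar M(\bar M-\bar M')}\le(1+\|M'\|)/n.
\]
If $\Theta$ is an eigenvector of $\bar M-\bar M'$ with eigenvalue $\nu>0$, the left side is at least $\nu^2$. This proves~\eqref{eq:reduction} when $\|M'\|\le\sqrt n$. In general, we may assume $\tr M'\sigma_S\le1$, since otherwise the left side of~\eqref{eq:reduction} is negative. The spectral projector $Q'$ of $M'$ on $[0,\sqrt n]$ then has probability at least $1-n^{-1/2}$. Replacing $M$ by $Q'MQ'$ changes $\tr M\sigma$ by $O(n^{-1/4})$ and does not increase $\tr M\tau$. This proves~\eqref{eq:reduction}.

Hence $\sigma\preceq\tau+\Delta$ for some $\Delta\succeq0$ of negligible trace. Following Datta and Renner~\cite{DR}, let $Y=\tau^{1/2}(\tau+\Delta)^{-1/2}$ and $\tilde\sigma=Y\sigma Y^\dagger\preceq\tau$. The operator $Y$ is a contraction, and
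\[
\|(I-Y)\sqrt\sigma\|_F^2\le\tr(2I-Y-Y^\dagger)\sigma\le\tr(2I-Y-Y^\dagger)(\tau+\Delta)\le2\tr\Delta.
\]
So $\|\tilde\sigma-\sigma\|_1$ is negligible. The function $f(x)=x/(x+\lambda)$ is operator monotone and bounded by $1$. Therefore
\[
\Phi_\lambda(Q\tilde\sigma Q)\le\tr\bigl[Q\tilde\sigma Q\,f(Q\tau Q)\bigr]\le\Phi_\lambda(Q\sigma_SQ)+\|\tilde\sigma-\sigma\|_1.
\]
The Lipschitz property of $\Phi_\lambda$ finishes the proof.
\end{proof}

For disjoint sets $T_1,\dots,T_r$, let $\dep(T_1,\dots,T_r)=\|\rho_{T_1\cup\dots\cup T_r}-\bigotimes_i\rho_{T_i}\|_1$. If the sets are not disjoint, let this quantity be $2$.

\begin{claim}\label{claim:decor}
There are a random pure state $\rho$ on $V$ and a fixed graph $\Gamma_0$ of degree at most $D$ such that $\Exp\tr H\rho\ge(1-1/k)OPT$ and the following holds. If $T_1,\dots,T_r$ are disjoint, have total size at most $m$, and have no $\Gamma_0$-edges between them, then $\Exp\dep(T_1,\dots,T_r)\le2^{-m}$.
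\end{claim}

\begin{proof}
Start from a top eigenvector of $H$. In one round, select each qudit independently with probability $1/(nk^2)$, and measure each selected qudit in a random basis from $\Omega$. Let $\rho$ be the state after a uniformly random number of rounds in $\{0,\dots,n-1\}$, where $n$ is chosen below. A given clause is untouched with probability at least $1-1/k$, which proves the energy bound.

Let $\epsilon=2^{-2m}$. Call a set $T$ of size at most $m$ \emph{connected} if $\Exp\dep(A,T\setminus A)\ge\epsilon$ for every nonempty proper subset $A$. Let $\Gamma_0$ join two qudits if they lie in a common connected set. We can cut $\bigcup_iT_i$ recursively into connected sets, with total expected error at most $m\epsilon$. Each resulting set lies in one $T_i$. Hence $\Exp\dep(T_1,\dots,T_r)\le(m+1)m\epsilon\le2^{-m}$.

To bound the degree, let $M=\lceil8(nk^2)^m/\epsilon\rceil$. Suppose that $A\cup S_1,\dots,A\cup S_M$ are connected, where $A,S_1,\dots,S_M$ are nonempty and disjoint. With probability at least $\epsilon/8$, at least $\epsilon M/8$ of the sets $S_i$ have $\dep(A,S_i)\ge\epsilon/2$. One more round then selects all of some such $S_i$ with probability at least $1/2$.

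The measurement on one qudit is an injective linear map, so measuring $S_i$ shrinks $\dep(A,S_i)$ by a factor of at most $2^{O(m)}$. By Pinsker's inequality, this measurement lowers the expected entropy of $A$ by at least $2^{-O(m)}$. The other measurements do not increase it, since entanglement entropy is monotone on average under local measurements. So one more round lowers $\Exp\Ent(A)$ by at least $2^{-O(m)}$, with a constant independent of $n$. Because the stopping time is uniform, this drop is at most $(m\log_2q)/n$. A suitable $n=2^{O(m)}$ gives a contradiction.

Thus $M=2^{O(m^2)}$, and the connected sets of a given size through a given qudit contain no sunflower with $M$ petals. By the sunflower lemma~\cite{ER}, there are at most $m!\,M^m=2^{O(m^3)}$ of them. The degree is therefore at most $D$.
\end{proof}

\subsection{Cutting a clause into windows}

From now on, $\rho$ is the random state from Claim~\ref{claim:decor}. For $X\subseteq V$, take a maximal family of disjoint sets $S\subseteq V\setminus X$ with $|S|\le k$ and $\Exp\Esq(X:S)\ge2^{-J}$. Let $\mathcal N(X)$ be its union. By monogamy, $|\mathcal N(X)|\le2^{2J}|X|$.

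\paragraph{Carving}
Fix a graph $\Gamma$ of degree at most $\Delta$, where $\Delta\ge2^{2J}$, and a number $0<\theta\le1$. Let $X_0(u)=\{u\}$. Let $X_{i+1}(u)$ consist of all $v\le u$ that lie in $X_i(u)$, lie in $\mathcal N(X_i(u))$, or have a $\Gamma$-neighbor in $X_i(u)$. Then $|X_i(u)|\le(3\Delta)^i$.

To \emph{carve} a subset $B$ of a clause, start with $U=B$ and repeat the following until $U$ is empty. Let $u=\max U$, and take the least $i$ with
\[
|U\cap X_{i+1}(u)|\le(1+\theta)|U\cap X_i(u)|.
\]
Output the \emph{block} $U\cap X_i(u)$, and delete $X_{i+1}(u)$ from $U$.

Always $i\le(2\ln k)/\theta$, so $|X_i(u)|\le2^L$ with $L=2\theta^{-1}\ln k\,\log_2(3\Delta)$. The blocks cover all but $\theta|B|$ qudits of $B$, and no $\Gamma$-edge joins two of them. If $A$ is a block and $S$ is the union of the later blocks, then $\Exp\Esq(A:S)<2^{-J}$. We say that the carving is \emph{sound} for an outcome $\rho$ if $\Esq(A:S)\le2^{-J/2}$ for all its blocks. The carving does not depend on the outcome, and it is sound except with negligible probability.

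Let $r_C=\ev{\psi_C}{\rho_C}$, and call $C$ \emph{active} if $r_C\ge k^{-2}$. For an active clause, the vector $\phi=\rho_C\psi_C/\sqrt{r_C}$ satisfies
\begin{equation}\label{eq:phi}
\pr\phi\preceq\rho_C,\qquad\langle\psi_C|\phi\rangle=\sqrt{r_C}.
\end{equation}
Call $B\subseteq C$ \emph{$h$-thin} if $\phi$ is within negligible distance of a vector of Schmidt rank at most $q^h$ across $(B,C\setminus B)$. Equivalently, $\|(I-\Pi)\phi\|$ is negligible for some projector $\Pi$ on $B$ of rank at most $q^h$. Adding or removing one qudit increases $h$ by at most one. We will iterate the next claim only a bounded number of times, so all implicit constants remain uniform.

\begin{claim}\label{claim:thin}
If $B$ is $h$-thin and its carving is sound, then every union of consecutive blocks is $(2h+2\theta|B|+4J)$-thin.
\end{claim}

\begin{proof}
The union $B'$ of all blocks is $h'$-thin for $h'=h+\theta|B|$. Let $\Pi$ be a corresponding projector, and let $\lambda=q^{-h'-J}$. Let $S$ be the union of a final segment of the blocks, and let $Q$ be the spectral projector of $\rho_S$ on $[0,\lambda q^{-J}]$. Then $\Phi_\lambda(Q\rho_SQ)\le q^{-J}$. Applying Claim~\ref{claim:major} once for each block before $S$ shows that $\Phi_\lambda(Q\rho_{B'}Q)$ is negligible. By~\eqref{eq:phi} and the inequality $x\le\lambda+x^2/(x+\lambda)$,
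\[
\|\Pi Q\phi\|^2\le\tr(\Pi Q\rho_{B'}Q)\le q^{h'}\lambda+\Phi_\lambda(Q\rho_{B'}Q).
\]
So $\|Q\phi\|^2\le\|\Pi Q\phi\|+\|(I-\Pi)\phi\|$ is negligible. Since $I-Q$ has rank at most $q^{h'+2J}$, the set $S$ is $(h'+2J)$-thin.

A union of consecutive blocks has the form $S'\setminus S$ for final segments $S\subseteq S'$. If $\Pi_S$ and $\Pi_{S'}$ are their projectors, then $\Pi_S\Pi_{S'}\phi$ is negligibly far from $\phi$. Its Schmidt rank across $S'\setminus S$ is at most the product of the two ranks.
\end{proof}

We perform two kinds of carving on each clause $C$.

\paragraph{Fine carvings}
Let $n_i=J^{500-i}$. We construct sets of levels $i=0,\dots,496$, with sizes in $[n_i,2n_i)$, starting from $C$ at level $0$. For $i<496$, carve each set of level $i$ with $\theta=J^3/n_i$, using the graph of pairs at $G$-distance at most $4$ and $\Delta=2^{9J}$. If some block has size at least $n_{i+1}$, we \emph{fail} and stop. Otherwise, merge consecutive blocks into sets of level $i+1$, discarding a remainder of size less than $n_{i+1}$.

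Each level loses an $O(1/J)$ fraction of the qudits. The sets of level $487$ are \emph{windows}; their sizes lie in $[J^{13},2J^{13})$. The sets of level $496$ are \emph{panes}; their sizes lie in $[J^4,2J^4)$.

\paragraph{Coarse carving}
Separately, carve $C$ with $\theta=J^{-100}$, using the graph of pairs at distance at most $3$ in $\Gamma_0\cup\Gamma(D^{-2})$ and $\Delta=2^{J^{297}}$. We fail if some block has size at least $J^{401}$.

\medskip
Call $C$ \emph{tame} if no carving fails.

\begin{claim}\label{claim:tame}
For every outcome $\rho$, the clauses that are active, are not tame, and have only sound carvings have negligible total weight.
\end{claim}

\begin{proof}
Consider the clauses that fail at one given level, or in the coarse carving, and let $n$ be the corresponding size threshold. Each has a block $A\subseteq X=X_i(u)$ with $|A|\ge n$. By Claim~\ref{claim:thin} and induction on the level, $A$ is $h$-thin, where
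\begin{itemize}
\item in a fine carving, $h=O(J^3)$, $n\ge J^4$, and $L=O(nJ^{-1}\log k)$;
\item in the coarse carving, $h=O(J^{400})$, $n=J^{401}$, and $L=O(J^{397}\log k)$.
\end{itemize}
In both cases $h+L=o(n)$. In particular, $|X|\le2^k$.

The set $T=C\cap X$ is $(h+|T\setminus A|)$-thin. View $\psi_C$ and $\phi$ as matrices $M_\psi$ and $M_\phi$ with rows indexed by a basis for $T$. The matrix $M_\psi^\dagger M_\phi$ has trace $\sqrt{r_C}\ge1/k$. Multiplying it by a suitable projector of rank at most $q^{h+|T\setminus A|}$ on $C\setminus T$ changes this trace negligibly. By~\eqref{eq:phi} and Cauchy--Schwarz,
\[
q^{|T|}\tr\bigl[(\psi_C)_T\,\rho_T\bigr]\ge q^{|T|}\|M_\psi^\dagger M_\phi\|_F^2\ge\frac{q^{n-h}}{4k^2}.
\]
Thus $C$ contributes at least $w_Cq^{n-h}/(4k^2)$ to $\tr H_X\rho_X$. By~\eqref{eq:price}, the sum of $\tr H_X\rho_X$ over all possible $X=X_i(u)$ is at most $2^{L+1}\sum_u\pi(u)\le2^{L+1}k^3$. So these clauses have total weight at most $2^{L+3}k^5q^{h-n}$, which is negligible.
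\end{proof}

A tame clause is split. Indeed, its panes are at $G$-distance more than $4$ from each other and cover all but $O(k/J)$ qudits. For panes $c$, the sets $U_c\setminus c$ are disjoint and lie outside all panes. So discarding the panes with $|U_c|>2|c|$ loses only $O(k/J)$ more qudits, and the remaining panes form a valid family of cells.

We arrange the windows of a tame clause into \emph{groups} of size $t$. First discard the windows that are not covered by coarse blocks; there are at most $J^{400}$ of them. Say that two windows conflict if they meet the same coarse block. A window conflicts with at most $2J^{414}$ windows. Greedily form groups of $t$ pairwise nonconflicting windows, and discard the at most $2tJ^{414}$ windows left over. In total we lose $O(J^{487})\le k/J$ qudits. From now on, a window means one that belongs to a group. Qudits in different windows of a group are at distance more than $3$ in $\Gamma_0\cup\Gamma(D^{-2})$.

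\subsection{From windows to pure blocks}

For $u$ in a window of a tame clause $C$, let $T(C,u)$ be the set of all $v\le u$ in that window. Let $\nu_u^0$ be the measure that puts mass $w_C/\pi(u)$ on $T(C,u)$ for each such $C$. Its total mass is at most $1$.

Call a clause \emph{good} for $\rho$ if it is active and tame, its carvings are sound, and each of its groups $B_1,\dots,B_t$ satisfies
\begin{align}
\dep(B_1,\dots,B_t)&\le2^{-m/2},\label{eq:ind1}\\
\int\dep(T_1,\dots,T_t)\,d\nu^0_{u_1}(T_1)\cdots d\nu^0_{u_t}(T_t)&\le2^{-m/2}\quad\text{for all }u_1\in B_1,\dots,u_t\in B_t.\label{eq:ind2}
\end{align}

Both left sides have expectation at most $2^{1-m}$. For~\eqref{eq:ind1}, this is Claim~\ref{claim:decor}. For~\eqref{eq:ind2}, call $v\in T_i$ \emph{near} if it equals $u_i$ or is adjacent to $u_i$ in $\Gamma(D^{-2})$. Near elements of different sets are neither equal nor $\Gamma_0$-adjacent. Any other fixed qudit belongs to $T_i$ with mass at most $D^{-2}$. So the tuples to which Claim~\ref{claim:decor} does not apply have mass at most $t^2m(D+1)D^{-2}\le2^{-m-1}$.

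There are at most $k^{t+1}=2^{o(m)}$ conditions per clause. By Markov's inequality, they all hold except with negligible probability. Let $p_C=w_Cr_C$ for good clauses and $p_C=0$ otherwise. Inactive clauses contribute at most $k^{-2}$ to the energy. By Claims~\ref{claim:decor} and~\ref{claim:tame}, we can fix an outcome $\rho$ with
\begin{equation}\label{eq:p}
p=\sum_Cp_C\ge(1-O(1/k))\,OPT.
\end{equation}

For $u$ in a window of a good clause $C$, let $e(C,u)$ be the minimum of $\dep(K,T(C,u)\setminus K)$ over all $G$-cliques $K$ with $u\in K\subseteq T(C,u)$. We bound it by intersecting $T(C,u)$ with a second random clause through $u$.

\begin{claim}\label{claim:pieces}
We have $\sum_Cp_C\sum_ue(C,u)\le pkJ^{-29}$, where $u$ ranges over the qudits in the windows of $C$.
\end{claim}

\begin{proof}
Let $d(u)$ be the sum of $p_C$ over the clauses that have $u$ in a window. When $d(u)>0$, let $\nu_u$ pick such a clause with probability $p_C/d(u)$. Call $u$ \emph{light} if $d(u)<k^{-10}\pi(u)$. Then $\sum_{u\text{ light}}d(u)\le k^{-7}$. If $u$ is not light and $C'\sim\nu_u$, then the law of $T(C',u)$ is at most $k^{10}\nu_u^0$.

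Fix a good clause $C$ with no light qudits in its windows. Since $\rho$ is pure and $C$ is active, the Schmidt decomposition across $C$ has a term $\alpha\otimes\beta$ with squared coefficient $\lambda\ge k^{-2}$. For every set $T$, the state $\alpha_{T\cap C}\otimes\beta_{T\setminus C}$ has fidelity at least $\sqrt\lambda$ with $\rho_T$, and it is dominated by $\lambda^{-2}\rho_{T\cap C}\otimes\rho_{T\setminus C}$. Here the fidelity is $\mathsf F(\sigma,\tau)=\|\sqrt\sigma\sqrt\tau\|_1$. Consequently,
\begin{equation}\label{eq:fid}
\mathsf F(\rho_T,\ \rho_{T\cap C}\otimes\rho_{T\setminus C})\ge\lambda^{3/2}\ge k^{-3}.
\end{equation}

Take a group $B_1,\dots,B_t$ of $C$ and qudits $u_i\in B_i$. Draw $C_i\sim\nu_{u_i}$ independently, and let $T_i=T(C_i,u_i)$. By~\eqref{eq:ind2}, $\Exp\dep(T_1,\dots,T_t)\le k^{10t}2^{-m/2}$. So $\dep(T_1,\dots,T_t)$ is negligible except with negligible probability. In that case, apply~\eqref{eq:fid} to $T=\bigcup_iT_i$. Continuity and multiplicativity of fidelity give
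\[
\prod_i\mathsf F(\rho_{T_i},\ \rho_{T_i\cap C}\otimes\rho_{T_i\setminus C})\ge k^{-3}/2.
\]
Since $\|\sigma-\tau\|_1^2\le8\ln(1/\mathsf F(\sigma,\tau))$, we get $\sum_i\dep(T_i\cap C,T_i\setminus C)=O(\sqrt{t\log k})$.

Average over $u_i\in B_i$, and sum over groups and clauses. The clauses with light qudits in their windows have total $p$-weight at most $k^{-7}$. Hence
\[
\sum_ud(u)\,\Exp_{C,C'\sim\nu_u}\dep\bigl(T(C',u)\cap C,\ T(C',u)\setminus C\bigr)\le O\Bigl(pk\sqrt{(\log k)/t}\Bigr)+2k^{-6}.
\]

Now fix $C'$ and a qudit $u$ that is not light. A qudit $v<u$ that is not adjacent to $u$ in $\Gamma(2^{-J})$ lies in $C\sim\nu_u$ with probability at most $k^{10}2^{-J}$. So, except with negligible probability, $T(C',u)\cap C$ is a $G$-clique containing $u$. The last display therefore bounds $\sum_{C'}p_{C'}\sum_ue(C',u)$, up to a negligible error and a contribution of at most $2k^{-7}$ from light qudits. The claim follows from $t\ge J^{60}$ and $p=\Omega(1/k)$.
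\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $\mathcal K$ be the family of all $G$-cliques $K$ with $|K|\le4J^4$ and $\Ent(K)\le J^{-5}$. Partition the union of $\mathcal K$ into \emph{atoms}, placing two qudits together if they belong to the same members of $\mathcal K$. Every atom is a $G$-clique. It is the intersection of at most $4J^4$ sets, each a member of $\mathcal K$ or the complement of one. Complements have equal entropy because $\rho$ is pure, and $\Ent(X\cap Y)\le\Ent(X)+\Ent(Y)$ by strong subadditivity. So every atom $A$ has entropy at most $4/J$, and $\rho_A$ has an eigenvalue at least $1-4/J$.

Choose a unit vector $\chi_A$ with $\ev{\chi_A}{\rho_A}\ge1-5/J$, taking it from the net if $|A|\le\ell$. Let $\calX$ be the packing of all labels $(A,\chi_A)$ with $|A|\le\ell$.

By Claim~\ref{claim:pieces}, the good clauses with $\sum_ue(C,u)\le kJ^{-28}$ have total $p$-weight at least $(1-1/J)p$. Fix such a clause $C$.

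\emph{Most windows have low entropy.}
The windows $B_1,\dots,B_t$ of a group are $O(J^3)$-thin. Let $\Pi_1,\dots,\Pi_t$ be their projectors. By~\eqref{eq:phi}, $\tr\rho\bigotimes_i\Pi_i\ge k^{-2}/2$. By~\eqref{eq:ind1}, $\prod_i\tr\rho\Pi_i\ge k^{-2}/4$. So all but $O(J^{13}\log k)$ of these windows have $\tr\rho\Pi_i\ge1-J^{-13}$, and hence entropy $O(J^3)$. In addition, at most $kJ^{-15}$ windows $B$ of $C$ have $\sum_{u\in B}e(C,u)>J^{-13}$. Thus all but $O(k/J)$ qudits of $C$ lie in windows $B$ with
\begin{equation}\label{eq:window}
\Ent(B)=O(J^3),\qquad\sum_{u\in B}e(C,u)\le J^{-13}.
\end{equation}

\emph{Most qudits lie in atoms inside windows.}
Cut a window satisfying~\eqref{eq:window} into \emph{pieces} as follows. Let $U$ be its remaining part, and let $u=\max U$. Remove the piece $K\cap U$, where $K$ is the clique that attains $e(C,u)$. Since $U\subseteq T(C,u)$, we have $\dep(K\cap U,U\setminus K)\le e(C,u)$. So $\rho_B$ is within $J^{-13}$ in trace norm of the product of its marginals on the pieces. By Fannes' inequality, the entropies of the pieces sum to $\Ent(B)+O(1)=O(J^3)$.

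Only $O(J^8)$ pieces of the window can have entropy above $J^{-5}$. Those among them of size at most $4J^4$ cover $O(J^{12})$ qudits. A piece is a $G$-clique, so it meets at most one pane. If it has size above $4J^4$, at least half of it lies outside the panes. It follows that pieces belonging to $\mathcal K$ cover all but $O(k/J)$ qudits of $C$. Each of these pieces is a union of atoms.

\emph{The tests pass on $\psi_C$.}
Measure $\pr{\chi_A}$ on $\rho$ for every atom $A$ inside a window of $C$. In one window, the total size of the failed atoms lies in $[0,2J^{13}]$ and has mean at most $10J^{12}$. By~\eqref{eq:ind1} and Hoeffding's inequality, the total over a group is at most $11tJ^{12}$ except with negligible probability. Let $P$ project onto the event that this holds in every group. On this event, the passed atoms cover all but $O(k/J)$ qudits of $C$. By~\eqref{eq:phi}, $\|(I-P)\phi\|$ is negligible, and
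\[
\sqrt{r_C}=\langle\psi_C|\phi\rangle\le\|P\psi_C\|+\|(I-P)\phi\|.
\]
So $\ev{\psi_C}P\ge r_C$ up to a negligible error.

Atoms of size at most $\ell$ that meet $\partial$ cover at most $\delta^3k/2$ qudits. Every atom contained in $C\setminus\partial$ lies in a single cell. Since all the tests commute,
\[
\ev{\psi_C}{P_{C,\calX}}\ge\ev{\psi_C}P-\sum_{A\subseteq C,\ |A|>\ell}\ev{\chi_A}{(\psi_C)_A}.
\]
The atoms are disjoint, so~\eqref{eq:price} gives
\[
\sum_Cw_C\sum_{A\subseteq C,\ |A|>\ell}\ev{\chi_A}{(\psi_C)_A}\le q^{-\ell}\sum_A\lambda_{\max}(H_A)\le k^{-7}\cdot k\cdot k^3=k^{-3}.
\]
Summing over the clauses under consideration and using~\eqref{eq:p} proves the theorem.
\end{proof}

\section{Approximation guarantee}\label{sec:final}

\begin{theorem}\label{thm:main}
For every $q\ge2$ and every sufficiently large fixed $k$, Max $k$-Local Hamiltonian on qudits of dimension $q$ has a randomized classical polynomial-time algorithm whose output has expected energy at least
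\[
\left(1-O\bigl(k^{-1/2000}\bigr)\right)\frac{(q-1)k}{q^k}\,OPT.
\]
The output is an explicit tensor product of states on at most $2^k$ qudits each. For qubits, the ratio is $(1-o_k(1))k/2^k$.
\end{theorem}

\begin{proof}
The clustering step examines $|V|^{O(2^k)}$ sets of bounded size, and the other steps are also polynomial for fixed $q$ and $k$. If the algorithm stops at the clustering step, the guarantee follows from~\eqref{eq:cluster} and $OPT\le1$. Otherwise, if $OPT<1/(qk)$, the random assignment alone contributes $(1-1/k)q^{-k}$, which is enough.

In the remaining case, Theorem~\ref{thm:structure} gives $SDP\ge(1-O(1/J))OPT$. Put $\alpha_k=(1-1/k)/(1+4\delta)$, and consider a split clause $C$. If~\eqref{eq:heavy} fails, the random assignment contributes
\[
\frac{1-1/k}{q^k}\ge\alpha_k\frac{(q-1)k}{q^k}\,s_C
\]
to its expected energy. If~\eqref{eq:heavy} holds, then by Claim~\ref{claim:success} the rounding procedure contributes at least
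\[
\frac1k\cdot\frac{k^3}{q^k}\ge\alpha_k\frac{(q-1)k}{q^k}\,s_C.
\]
All other clauses have nonnegative energy. Therefore
\[
\Exp[\text{energy}]\ge\alpha_k\frac{(q-1)k}{q^k}\,SDP\ge(1-O(\delta))\frac{(q-1)k}{q^k}\,OPT,
\]
and $\delta=k^{-1/2000}$.
\end{proof}

\end{document}
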